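\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\stP}{\mathscr{P}}
\newcommand{\stQ}{\mathscr{Q}}
\newcommand{\stT}{\mathscr{T}}
\newcommand{\stV}{\mathscr{V}}
\newcommand{\stW}{\mathscr{W}}
\newcommand{\stX}{\mathscr{X}}
\newcommand{\stY}{\mathscr{Y}}
\newcommand{\stZ}{\mathscr{Z}}
\newcommand{\Cat}{\mathscr{C}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
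\newcommand{\sG}{\mathcal{G}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sJ}{\mathcal{J}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Coh}{\mathsf{Coh}}
\newcommand{\inj}{\hookrightarrow}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title[Artin algebraization for fundamental pairs]{Artin algebraization for fundamental pairs with applications to \'etale, smooth and syntomic neighborhoods}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14B12, 14D23, 14L24}

\begin{abstract}
We prove Artin algebraization along closed substacks of the form $[\Spec A/\GL_n]$, without linear reductivity. It follows that \'etale morphisms with such a source extend from any closed substack of a quasi-separated stack with affine stabilizers, and that henselizations exist along such substacks. In the linearly reductive case, we extend smooth and syntomic morphisms without the hypotheses on excellence, characteristics and the resolution property imposed by Alper, Hall, Halpern-Leistner and Rydh. We also construct smooth neighborhoods of morphisms that need not be flat over any substack of the target.
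\end{abstract}

\maketitle

\section{Introduction}

This paper removes linear reductivity from the algebraization theorem of Alper, Hall, Halpern-Leistner and Rydh \cite[Thm.~2.3]{AHHLR}, and removes the side conditions from their local structure theorem.

An algebraic stack is \emph{fundamental} if it is affine over $B\GL_{n,\ZZ}$ for some $n$, and \emph{linearly fundamental} if it is also cohomologically affine. The two notions agree over $\QQ$. In characteristic $p$ the second excludes $B\GL_2$ and $B(\ZZ/p\ZZ)$.

A \emph{pair} $(\stW,\stW_0)$ is a stack with a closed substack, whose $n$th infinitesimal neighborhood we denote by $\stW_n$. The pair is \emph{complete} if $\stW$ is noetherian with affine diagonal and $\Coh(\stW)\to\varprojlim\Coh(\stW_n)$ is an equivalence. An \emph{adic sequence} $\stZ_\bullet$ is a sequence of closed immersions $\stZ_0\inj\stZ_1\inj\cdots$ of noetherian stacks in which $\stZ_n$ is the $n$th neighborhood of $\stZ_0$ in $\stZ_m$ for all $m\geq n$. An adic sequence over a stack $\stX$ is \emph{formally versal} if, for all nilpotent immersions $\stZ_0\inj\stT'\inj\stT''$ over $\stX$, every morphism $\stT'\to\stZ_n$ under $\stZ_0$ and over $\stX$ extends to an $\stX$-morphism $\stT''\to\stZ_m$ for some $m\geq n$.

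\begin{theorem}[Artin algebraization for fundamental pairs]\label{T:alg}
Let $\stX$ be an algebraic stack, locally of finite type over an excellent affine scheme $S$. Let $\stZ_\bullet$ be a formally versal adic sequence over $\stX$ such that $\stZ_0$ is fundamental and of finite type over $S$. Assume that either
\begin{enumerate}
\item $\stX$ is quasi-separated with affine stabilizers; or
\item $\stX$ has quasi-separated diagonal, and $\stZ_\bullet$ comes from a complete pair $(\stZ,\stZ_0)$ and a morphism $\eta\colon\stZ\to\stX$.
\end{enumerate}
Then there are a fundamental pair $(\stW,\stW_0)$ of finite type over $S$, a smooth morphism $\xi\colon\stW\to\stX$, and compatible isomorphisms $\stZ_n\simeq\stW_n$ over $\stX$. In case \textup{(2)}, they are induced by a morphism $\varphi\colon\stZ\to\stW$ with $\xi\circ\varphi\simeq\eta$.
\end{theorem}

The main theorem of \cite{AHHLR} is case (2) with $\stZ$ linearly fundamental.

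\subsection*{Application: Local structure of stacks}

\begin{theorem}[Local structure along closed substacks]\label{T:local}
Let $\stX$ be a quasi-separated algebraic stack with affine stabilizers and let $\stX_0\inj\stX$ be a closed immersion. Let $f_0\colon\stW_0\to\stX_0$ be flat and locally of finite presentation, with $\stW_0$ fundamental. Assume that one of the following holds:
\begin{enumerate}
\item $f_0$ is \'etale;
\item $f_0$ is smooth or syntomic, and $\stW_0$ is linearly fundamental;
\item $\stX$ is locally of finite type over an excellent affine scheme, and $f_0$ extends to a compatible system of flat morphisms $f_n\colon\stW_n\to\stX_n$.
\end{enumerate}
Then $f_0$ is the restriction to $\stX_0$ of a flat morphism $f\colon\stW\to\stX$, locally of finite presentation, with $\stW$ fundamental. We can take $f$ to be \'etale, smooth or syntomic if $f_0$ is so. In case \textup{(3)}, we can arrange that $f|_{\stX_N}\simeq f_N$ for any given $N$.
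\end{theorem}

In \cite[Thms.~1.3 and 5.1]{AHHLR}, the stack $\stW_0$ is always linearly fundamental. Those theorems also need either an excellent base or one of the conditions (FC), (PC), (N) on characteristics and stabilizers. Their syntomic case needs one of these three conditions together with the resolution property for $\stX_0$.

The hypothesis that $\stW_0$ be fundamental is necessary for the conclusion, and so is the existence of the $f_n$ in (3). Part (2) is false without the word ``linearly'' (Example~\ref{E:alpha}). For the residual gerbe of a closed point with reductive stabilizer, part (1) reduces to the statement of \cite[Conj.~6.15]{AH26}. A closed substack, unlike a point, can meet infinitely many characteristics, and much of our work goes into treating them simultaneously.

\subsection*{Application: Smooth neighborhoods of morphisms}

Our next result needs no flatness and no formal data. We say that a noetherian stack has \emph{enough perfect complexes} if every coherent sheaf receives a map from a perfect complex that is surjective on $\sH^0$. This holds trivially for regular stacks.

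\begin{theorem}[Smooth neighborhoods of morphisms]\label{T:factor}
Let $\eta\colon\stZ\to\stX$ be a morphism from a fundamental stack to a quasi-separated algebraic stack with affine stabilizers. Assume that one of the following holds:
\begin{enumerate}
\item $\eta$ is unramified and of finite presentation;
\item $\stZ$ is linearly fundamental;
\item $\stX$ is of finite type over a noetherian ring, has quasi-affine diagonal, and has enough perfect complexes.
\end{enumerate}
Then $\eta$ factors as an affine morphism $\stZ\to\stW$ followed by a smooth morphism $\stW\to\stX$, with $\stW$ fundamental. If $\eta$ is locally of finite type, the first morphism can be taken to be a closed immersion. In case \textup{(1)}, the second can moreover be taken to be \'etale.
\end{theorem}

For example, let $x$ be a rational point of a smooth stack with quasi-affine diagonal over any field. Let $H$ be a reductive subgroup of the stabilizer of $x$; the stabilizer itself is arbitrary. By (3), there is a smooth chart $[\Spec A/\GL_n]$ with a closed point over $x$ whose stabilizer is $H$. For linearly reductive $H$, such charts are constructed in \cite{AHR}. For $\stZ$ the spectrum of a field, (2) is closely related to the existence of smooth-Nisnevich coverings \cite{DH}. We have not been able to decide whether Theorem~\ref{T:factor} holds without any of the assumptions (1)--(3).

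\subsection*{Application: Henselizations}

Following \cite{AHHLR}, the \emph{henselization} of $\stX$ along $\stX_0$ is the initial pro-\'etale $\stX$-stack equipped with a lift of $\stX_0$. Here pro-\'etale means a limit of quasi-separated \'etale morphisms, not necessarily representable, with eventually affine transition maps.

\begin{theorem}[Henselizations along fundamental substacks]\label{T:hensel}
A quasi-separated algebraic stack with affine stabilizers has a henselization along every fundamental closed substack, and this henselization is fundamental.
\end{theorem}

For linearly fundamental substacks satisfying (FC), (PC) or (N), this is \cite[Thm.~1.7]{AHHLR}.

\subsection*{Methods}

The route through effectivity, Tannaka duality and approximation is that of \cite{AHR,AHHLR}. We replace linear reductivity by a vanishing theorem for Steinberg modules. The use of these modules to kill cohomology goes back to \cite{CPSK}. Van der Kallen proved a uniform version over algebras with good Grosshans filtration \cite[Prop.~1.4]{vdK}, and we deduce ours from his finiteness theorem.

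One intermediate step is coherent completeness (Lemma~\ref{L:complete}). For a local ring of invariants, this was conjectured and partly proved in \cite{AHL23}, and it is treated in \cite[\S4.4]{BK}. We include a short proof of the form we need. Theorem~\ref{T:factor}(2) adapts Schlessinger's construction of hulls \cite{Sch}.

\section{Artin algebraization}

In this section we prove Theorem~\ref{T:alg}. Throughout, $G=\GL_{n,\ZZ}$ for some $n\geq1$, and a \emph{representation} is a $G$-module that is finite free over $\ZZ$. A representation $V$ defines a vector bundle $V_{\stZ}$ on every stack $\stZ$ over $BG$. For an adic sequence $\stZ_\bullet$, we write $\Gr\stZ_\bullet$ for the associated graded $\sO_{\stZ_0}$-algebra. It is generated by its coherent degree one part.

\subsection{Preliminary results}

We use the following known facts.

\begin{enumerate}
\item[(F1)] On $\stZ=[\Spec A/G]$, every quasi-coherent sheaf of finite type is a quotient of some $V_\stZ$. If $I,J$ are invariant ideals with $I+J=A$, then $I^G+J^G=A^G$ \cite{Alp,FvdK}. Hence every open neighborhood of the closed substack defined by $J$ contains a fundamental one of the form $\{h\neq0\}$ with $h\in1+J^G$. We refer to the passage to such a neighborhood as \emph{shrinking}.

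\item[(F2)] Let $G$ act on an algebra $A$ of finite type over a noetherian ring $R$, and let $M$ be a finite equivariant $A$-module. Then $A^G$ is of finite type over $R$ \cite{FvdK}, and every $H^i(G,M)$ is a finite $A^G$-module (apply \cite[Thm.~10.5]{vdK} to $A\oplus M$).

\item[(F3)] A fundamental stack is linearly fundamental if and only if its closed points have linearly reductive stabilizers. Its quasi-coherent sheaves then have no higher cohomology. If a limit of fundamental stacks with affine transition maps, over a semilocal localization of $\ZZ$, is linearly fundamental, then so are all sufficiently late terms. See \cite[Cor.~13.7, Thm.~15.3]{AHR}.

\item[(F4)] (Tannaka duality.) Let $(\stZ,\stZ_0)$ be a complete pair and $\stX$ a noetherian stack. Then $\Hom(\stZ,\stX)\simeq\varprojlim\Hom(\stZ_n,\stX)$ if $\stX$ has quasi-affine diagonal, or if $\stX$ has affine stabilizers and $\stZ_0$ is quasi-excellent. See \cite{HR19} and \cite[\S2.1]{AHHLR}.

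\item[(F5)] A quasi-compact and quasi-separated stack with affine stabilizers is a limit, with affine transition maps, of stacks of finite presentation over $\ZZ$ with affine stabilizers \cite{Ryd23}, \cite[Thm.~2.8]{HR15}. The usual limit arguments apply, and affineness of a morphism descends to a finite stage \cite[Thm.~C, App.~B]{Ryd15}.

\item[(F6)] A nilpotent thickening of an affine scheme is affine \cite[Cor.~8.2]{Ryd15}. The pushout of a nilpotent immersion along an affine morphism exists among algebraic stacks, and its structure sheaf is the fiber product \cite[Prop.~A.2]{Hall}.
\end{enumerate}

We also use repeatedly that a surjective endomorphism of a coherent sheaf is an isomorphism.

\subsection{A vanishing theorem}

For a dominant weight $\lambda$ of $G$, let $\nabla(\lambda)$ and $\Delta(\lambda)$ be the induced module and the Weyl module over $\ZZ$. Thus $\Delta(\lambda)^\vee=\nabla(\lambda^*)$, where $\lambda^*=-w_0\lambda$. A tensor product of induced modules has a finite filtration by induced modules, and so has no higher cohomology \cite[II.4.13, II.4.21, II.B]{Jan}. The sum $C=\bigoplus_\lambda\nabla(\lambda)$ is the ring of functions on $G$ modulo a maximal unipotent subgroup. It is finitely generated \cite[Lem.~23]{FvdK}.

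For $q\geq1$, put
\[
\lambda_q=(q-1)(n-1,n-2,\dots,0),\qquad
E_q=\nabla(\lambda_q)\otimes\nabla(\lambda_q^*)=\Hom(\Delta(\lambda_q),\nabla(\lambda_q)).
\]
The canonical map $\Delta(\lambda_q)\to\nabla(\lambda_q)$ is an isomorphism on highest weight spaces. It therefore defines a $G$-map $u_q\colon\ZZ\to E_q$ with free cokernel. If $q$ is a power of a prime $p$, then both modules reduce modulo $p$ to the simple Steinberg module \cite[II.3.18--19]{Jan}. Over $\ZZ_{(p)}$, we can then identify $E_q$ with the algebra $\End\nabla(\lambda_q)$, and $u_q$ with its unit.

\begin{proposition}\label{P:vanish}
Let $A$ and $M$ be as in \textup{(F2)} and let $i>0$.
\begin{enumerate}
\item The group $H^i(G,M)$ is killed by a positive integer.
\item If $p$ is a prime, then $H^i(G,M\otimes E_q)\otimes\ZZ_{(p)}=0$ for all large powers $q$ of $p$.
\item There is a surjection of representations $W\to\ZZ$ with $H^i(G,M\otimes W^\vee)=0$.
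\end{enumerate}
\end{proposition}

\begin{proof}
(1) The group is a finite $A^G$-module, and it is torsion because $G_\QQ$ is linearly reductive.

(2) Let $V$ be a representation. For large $q$, the weight $\lambda_q+\mu$ is dominant for every weight $\mu$ of $V$. By the tensor identity and Kempf vanishing, $V\otimes\nabla(\lambda_q)$ is then filtered by the $\nabla(\lambda_q+\mu)$, so $V\otimes E_q$ has no higher cohomology. The same conclusion holds for any $G$-module that is finite over $\ZZ$, since it has a two-term resolution by representations.

Put $P=M\otimes C\otimes C$. By (F2), $H^i(G,P)$ has finitely many generators over $(A\otimes C\otimes C)^G$. Each comes from a $G$-submodule of $P$ that is finite over $\ZZ$. The map
\[
u_q\colon H^i(G,P)\to H^i(G,P\otimes E_q)
\]
is linear over these invariants, so it is zero for large $q$. Since $E_q$ is a direct summand of $C\otimes C$, the map
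\[
u_q\colon H^i(G,M\otimes E_q)\to H^i(G,M\otimes E_q\otimes E_q)
\]
is zero as well. If $q$ is a power of $p$, the multiplication of $E_q$ gives a left inverse to this map over $\ZZ_{(p)}$. This proves (2).

(3) Choose $N>0$ killing $H^i(G,M\otimes C)$. For each prime $p\mid N$, choose a power $q(p)$ of $p$ with $H^i(G,M\otimes C\otimes E_{q(p)})\otimes\ZZ_{(p)}=0$. Let $W^\vee=\bigotimes_{p\mid N}E_{q(p)}$, and let $W\to\ZZ$ be dual to $\bigotimes u_{q(p)}$. The module $W^\vee$ is filtered by summands of $C$. For each $p\mid N$, it is also filtered by summands of $C\otimes E_{q(p)}$. Hence $H^i(G,M\otimes W^\vee)$ vanishes at every prime.
\end{proof}

\begin{lemma}\label{L:lift}
Let $\stZ_0=[\Spec A_0/G]$ be of finite type over a noetherian ring.
\begin{enumerate}
\item Let $\stZ_n=[\Spec A_n/G]$ be an adic sequence over $BG$ and let $(M_n)\in\varprojlim\Coh(\stZ_n)$. For every $G$-map $V\to M_k$ from a representation, there is a surjection of representations $V'\to V$ such that $V'\to M_k$ lifts to compatible $G$-maps $V'\to M_n$ for all $n\geq k$.
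\item For every $\sK\in D^b_{\mathrm{coh}}(\stZ_0)$, there is a map $V_{\stZ_0}\to\sK$ that is surjective on $\sH^0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The module $M=\bigoplus_n\ker(M_n\to M_{n-1})$ is finite over $\Gr\stZ_\bullet$. Choose $W\to\ZZ$ with $H^1(G,M\otimes V^\vee\otimes W^\vee)=0$. For $V'=V\otimes W$, this group contains all the obstructions.

(2) Start from a surjection $V_{\stZ_0}\to\sH^0(\sK)$ and lift it through the finitely many truncations of $\tau_{\leq0}\sK$. The $k$th obstruction lies in $H^{k+1}(\stZ_0,\sH^{-k}(\sK)\otimes V^\vee)$. It vanishes once $V$ is replaced by a suitable $V\otimes W$.
\end{proof}

\subsection{Effectivity}

A given morphism $\stZ_0\to B\GL_n$ need not extend to a thickening. We correct it one prime at a time, changing the group at each step so that the earlier corrections survive.

\begin{proposition}\label{P:bundle}
Let $\stZ_\bullet$ be an adic sequence such that $\stZ_0$ is fundamental and of finite type over a noetherian ring. Then there are compatible affine morphisms $\stZ_k\to B\GL_m$, for some $m$ and all $k$.
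\end{proposition}

\begin{proof}
Let $\sE$ be a vector bundle on $\stZ_0$ and $\Lambda\subseteq\QQ$ a subring. Say that $\sE$ \emph{extends over $\Lambda$} if $\sE\otimes\Lambda$ extends to a compatible system of vector bundles on the $\stZ_k\otimes\Lambda$. By deformation theory, this holds if
\[
H^2(\stZ_0,\sE\otimes\sE^\vee\otimes\Gr\stZ_\bullet)\otimes\Lambda=0.
\]
Start with a bundle $\sE$ of rank $n$ whose classifying morphism is affine. By Proposition~\ref{P:vanish}(1), it extends over $\ZZ[1/N]$ for some $N$.

Let $p\mid N$, let $q$ be a power of $p$, and consider the representation
\[
V=\nabla(\lambda_q)\otimes(\ZZ^n\oplus\ZZ)
\]
of $\GL_n$, where $\ZZ^n$ is standard and $\ZZ$ is trivial. The map $\GL_n\to\GL(V)$ is a closed immersion, so $\GL(V)/\GL_n$ is affine \cite[\S9]{Alp}. Thus the bundle $V(\sE)$ associated with $\sE$ again has an affine classifying morphism. By Proposition~\ref{P:vanish}(2), applied to $(\sE\oplus\sO)\otimes(\sE\oplus\sO)^\vee\otimes\Gr\stZ_\bullet$, it extends over $\ZZ_{(p)}$ if $q$ is large. It also extends over every ring over which $\sE$ extends, because we can apply $V$ to an extension of $\sE$.

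Replace $\sE$ by $V(\sE)$ and $n$ by its rank, and repeat for the next prime dividing $N$. In the end, $\sE$ extends over $\ZZ[1/N]$ and over $\ZZ_{(p)}$ for all $p\mid N$. These rings form an fpqc covering of $\Spec\ZZ$ by monomorphisms, and any two of them meet in $\Spec\QQ$. Any two extensions over $\QQ$ are isomorphic, since $H^1$ vanishes on $\stZ_0\otimes\QQ$. Identifying each with the one from $\ZZ[1/N]$ gives a descent datum, so $\sE$ extends over $\ZZ$. The resulting morphisms are affine by (F6).
\end{proof}

\begin{lemma}\label{L:complete}
Let $G$ act on a ring $B$, with invariant ideal $J$. Suppose that $B^G$ is noetherian and $J^G$-adically complete, and that $B$ is of finite type over $B^G$. Then the pair $(\stP,\stP_0)=([\Spec B/G],[\Spec(B/J)/G])$ is complete.
\end{lemma}

\begin{proof}
Let $M$ be a finite equivariant $B$-module. We first show that $M^G=\varprojlim(M/J^nM)^G$, following Grothendieck's proof of the theorem on formal functions. There are exact sequences
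\[
0\to M^G/(J^nM)^G\to(M/J^nM)^G\to K_n\to0,
\]
where $K_n=\ker\bigl(H^1(G,J^nM)\to H^1(G,M)\bigr)$. By (F2) for the Rees algebra, $\bigoplus(J^n)^G$ is of finite type over $B^G$, and both $\bigoplus(J^nM)^G$ and $K=\bigoplus K_n$ are finite graded modules over it. Hence there is a $d\geq1$ such that $K$ is generated in degrees at most $d$ and
\[
(J^{n+d}M)^G=(J^d)^G\cdot(J^nM)^G,\qquad K_{n+d}=(J^d)^G\cdot K_n\qquad(n\gg0).
\]
By the first equality, the $(J^nM)^G$ define the $J^G$-adic topology on the complete module $M^G$. As a $B^G$-module, $K_n$ is killed by $(J^n)^G$. So the ideal $(J^d)^G\subseteq B^G$, acting in degree zero, kills the generators of $K$, and hence all of $K$. By the second equality, the transition map $K_{n+d}\to K_n$ is zero for large $n$. The claim follows.

Apply the claim to $M\otimes V^\vee$ and use presentations by the bundles $V_\stP$. This shows that $\Coh(\stP)\to\varprojlim\Coh(\stP_n)$ is fully faithful. By Lemma~\ref{L:lift}(1) and Nakayama's lemma, every object of the abelian category $\varprojlim\Coh(\stP_n)$ is a quotient of the completion of some $V_\stP$. It is therefore the cokernel of a map between two such completions, and so lies in the essential image.
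\end{proof}

\begin{proposition}[Effectivity]\label{P:effective}
Let $\stZ_\bullet$ be an adic sequence over a noetherian ring $R$, with $\stZ_0$ fundamental and of finite type. Then $\stZ_\bullet$ comes from a complete fundamental pair $(\stZ,\stZ_0)$ over $R$. This pair is of finite type over a noetherian affine pair $(T,T_0)$ with $T_0$ of finite type over $R$.
\end{proposition}

\begin{proof}
By Proposition~\ref{P:bundle}, we can write $\stZ_n=[\Spec A_n/G]$ compatibly. By Lemma~\ref{L:lift}(1), there are compatible $G$-maps $V\to A_n$ such that $B=R\otimes\Sym V\to A_1$ is surjective. Then every $B\to A_n$ is surjective. If $J=\ker(B\to A_0)$, we have $A_n=A_{n+1}/J^{n+1}A_{n+1}$.

Let $D$ be the $J^G$-adic completion of $B^G$, and put $\widehat B=B\otimes_{B^G}D$. By flat base change, $\widehat B^G=D$ and $(J\widehat B)^G=J^GD$. Also $\widehat B/J^n\widehat B=B/J^n$. By Lemma~\ref{L:complete}, the surjections $B/J^{n+1}\to A_n$ come from an equivariant quotient $\widehat B\to A$. Take $\stZ=[\Spec A/G]$, $T=\Spec D$ and $T_0=\Spec(B^G/J^G)$. Completeness passes to closed substacks, so $(\stZ,\stZ_0)$ is complete.
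\end{proof}

\subsection{Proof of Theorem~\ref{T:alg}}

\begin{proposition}\label{P:weak}
Keep the assumptions of Theorem~\ref{T:alg}, except for formal versality. For every $N$, there are a fundamental pair $(\stW,\stW_0)$ of finite type over $S$, a morphism $\stW\to\stX$, an isomorphism $\stW_N\simeq\stZ_N$ over $\stX$, and an isomorphism of graded $\sO_{\stZ_0}$-modules $\Gr\stW_\bullet\simeq\Gr\stZ_\bullet$.
\end{proposition}

\begin{proof}
Let $(\stZ,\stZ_0)\to(T,T_0)$ be as in Proposition~\ref{P:effective}. In case (1), apply (F4) to a quasi-compact open substack of $\stX$ containing the image of $\stZ_0$. This gives a morphism $\stZ\to\stX$. In case (2), (F4) identifies $\stZ$ with the given complete stack. For a fundamental pair over $\stX$ that is of finite type over such a pair $(T,T_0)$, the assertion is the weak algebraization theorem \cite[Prop.~2.12]{AHHLR}, which does not assume linear reductivity.
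\end{proof}

\begin{lemma}\label{L:rigid}
Let $\stX$ be locally noetherian. Let $\stZ_\bullet$ be a formally versal adic sequence over $\stX$ such that $\stZ_0$ has affine diagonal.
\begin{enumerate}
\item Let $\stW_\bullet$ be an adic sequence over $\stX$ with $\stW_1=\stZ_1$. If $\stW_\bullet$ is formally versal, or if $\Gr\stW_\bullet\simeq\Gr\stZ_\bullet$ as graded modules, then the identity of $\stZ_1$ extends to an isomorphism $\stW_\bullet\simeq\stZ_\bullet$ over $\stX$.
\item If $\stZ_\bullet$ comes from a pair $(\stW,\stZ_0)$ that is locally of finite type over $\stX$, then $\stW\to\stX$ is smooth at the points of $\stZ_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Versality gives compatible morphisms $\stW_n\to\stZ_n$ extending the identity of $\stZ_1$. The induced map $\Gr\stZ_\bullet\to\Gr\stW_\bullet$ is surjective, because it is so in degrees $0$ and $1$. Under either assumption, there is also a graded surjection in the other direction. So the map is bijective in each degree, and each $\stW_n\to\stZ_n$ is an isomorphism.

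(2) Let $T'\inj T''$ be a closed immersion of local artinian schemes over $\stX$, and let $T'\to\stW$ be an $\stX$-morphism with image in $|\stZ_0|$. It factors through an affine morphism $T'\to\stZ_n$. By versality, the identity of $\stZ_n$ extends to a morphism from the pushout $\stZ_n\amalg_{T'}T''$ to some $\stZ_m$. Thus $T'\to\stW$ extends to $T''$, and the infinitesimal criterion for smoothness applies.
\end{proof}

Conversely, the neighborhoods of a linearly fundamental closed substack of a smooth noetherian $\stX$-stack $\stY$ form a formally versal sequence. Indeed, $\LL_{\stY/\stX}$ is perfect of Tor-amplitude $[0,1]$, so the obstructions vanish; compare \cite[Lem.~2.10]{AHHLR}.

\begin{proof}[Proof of Theorem~\ref{T:alg}]
Apply Proposition~\ref{P:weak} with $N=1$, then Lemma~\ref{L:rigid}, and shrink $\stW$ so that $\xi$ is smooth. In case (2), (F4) gives $\varphi$. The morphism $\Isom(\xi\circ\varphi,\eta)\to\stZ$ is representable, quasi-separated and locally of finite type. It has compatible sections over the $\stZ_n$, and they lie in a quasi-compact open substack. By (F4), they come from a section over $\stZ$.
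\end{proof}

\section{\'Etale and flat neighborhoods}

In this section we prove parts (1) and (3) of Theorem~\ref{T:local} and construct henselizations. A flat formal neighborhood need not be versal, but the associated graded module detects flatness.

\begin{proof}[Proof of Theorem~\ref{T:local}\textup{(3)}]
Write $\stZ_\bullet$ for the adic sequence formed by the sources of the $f_n$. Apply Proposition~\ref{P:weak} with $N\geq1$ to obtain $f\colon\stW\to\stX$. Let $\sI$ and $\sJ$ be the ideals of $\stX_0\inj\stX$ and $\stW_0\inj\stW$. Since $\stW_1\simeq\stZ_1$ over $\stX$, we have $\sI\sO_\stW+\sJ^2=\sJ$. By Nakayama's lemma, $\sI\sO_\stW=\sJ$ after shrinking. Thus $f|_{\stX_N}\simeq f_N$, and we have surjections
\[
f_0^*(\sI^n/\sI^{n+1})\to\sJ^n/\sJ^{n+1}\qquad(n\geq0).
\]
The target is isomorphic to $\Gr^n\stZ_\bullet$. So is the source, because $f_n$ is flat. Hence these surjections are bijective. By the local criterion for flatness, $f$ is flat at the points of $\stW_0$, and so everywhere after shrinking. For a flat morphism locally of finite presentation, being \'etale, smooth or syntomic at a point is an open condition that depends only on the fiber. A further shrinking completes the proof.
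\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:local}\textup{(1)}]
We may assume that $\stX$ is quasi-compact. Write $\stX=\varprojlim\stX^\lambda$ as in (F5), and let $\stX_0^\lambda$ be the schematic image of $\stX_0$ in $\stX^\lambda$. Then $\stX_0=\varprojlim\stX_0^\lambda$. For large $\lambda$, the morphism $f_0$ is pulled back from an \'etale morphism $\stW_0^\lambda\to\stX_0^\lambda$ with $\stW_0^\lambda$ fundamental. \'Etale morphisms extend uniquely over nilpotent thickenings, so part (3) extends this one over $\stX^\lambda$. Now pull back along the affine morphism $\stX\to\stX^\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:hensel}]
Extend the identity of the closed substack $\stX_0$ to an \'etale morphism $[\Spec A/G]\to\stX$, and let $J\subseteq A$ be the ideal of $\stX_0$. Let $(A^G)^h$ be the henselization of $A^G$ along $J^G$. Put $A^h=A\otimes_{A^G}(A^G)^h$ and $\stX^h=[\Spec A^h/G]$. This is a fundamental pro-\'etale neighborhood of $\stX_0$.

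It suffices to show that if $\stV\to\stX^h$ is \'etale and quasi-separated, then every section $s_0$ over $\stX_0$ extends to $\stX^h$. Indeed, applying this to the diagonal and the double diagonal of $\stV\to\stX^h$ gives uniqueness up to unique isomorphism.

We may assume that $\stV$ is quasi-compact. Then $\stV$ and $s_0$ descend to a finitely generated $G$-stable subring $B\subseteq A^h$ with its ideal $I=B\cap JA^h$. The section extends uniquely modulo every power of $I$. By Lemma~\ref{L:complete} and (F4), it extends after base change to the $I^G$-adic completion of $B^G$. The ring $B^G$ is of finite type over $\ZZ$, and the functor of isomorphism classes of sections is limit preserving on $B^G$-algebras. By Artin approximation for henselian pairs \cite[Thm.~3.4]{AHR}, there is a section over the henselization $(B^G)^h$ that agrees with this one modulo $I^G$. Pull it back along $(B^G)^h\to(A^G)^h$.
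\end{proof}

\section{Smooth neighborhoods of morphisms}

In this section we prove Theorem~\ref{T:factor}. In cases (2) and (3), it is enough to find a factorization with $\stZ\to\stW$ affine. If $\eta$ is locally of finite type, (F1) then embeds $\stZ$ in a vector bundle over $\stW$.

\begin{proof}[Proof of Theorem~\ref{T:factor}\textup{(1)}]
By \cite[Thm.~1.2]{Ryd11}, $\eta$ factors as a closed immersion $\stZ\inj\stV$ followed by an \'etale morphism $\stV\to\stX$ of finite presentation. The stack $\stV$ has affine stabilizers. Apply Theorem~\ref{T:local}(1) to $\stZ\inj\stV$ and the identity of $\stZ$.
\end{proof}

\subsection{Linearly fundamental sources}

A linearly fundamental stack need not be a limit of noetherian ones \cite{AHR}. We therefore construct formal neighborhoods separately over two localizations of $\ZZ$ and glue them. To make them match, we first fix their common first-order part.

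Let $\stX$ be a stack over $BG$, of finite presentation over a subring of $\QQ$. Let $\Cat$ be the category of $\stX$-stacks that are affine over $BG$. Its objects are representable over $\stX$ and its morphisms are affine. By (F6), it is closed under nilpotent thickenings and pushouts along them. The square-zero extensions of $\stZ\in\Cat$ by $\sM$ are classified, functorially in $\sM$, by $\Ext^1(\LL_{\stZ/\stX},\sM)$ \cite[Thm.~1.1]{Ols}.

\begin{definition}
A square-zero extension $\stZ_0\inj\stZ_1$ in $\Cat$ is \emph{$1$-smooth} if it has the following property. Let $\stT_0\inj\stT'\inj\stT''$ be closed immersions in $\Cat$, where $\stT_0$ is linearly fundamental and has square-zero ideal in $\stT''$. Then every morphism $\stT'\to\stZ_1$ that maps $\stT_0$ into $\stZ_0$ extends to $\stT''$.
\end{definition}

This property is preserved by tensoring with a subring of $\QQ$.

\begin{lemma}\label{L:first}
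Every $\stZ_0\in\Cat$ of finite type has a $1$-smooth extension of finite type.
\end{lemma}

\begin{proof}
Put $L=\tau_{\geq-1}\LL_{\stZ_0/\stX}$. By Lemma~\ref{L:lift}(2), there is an exact triangle
\[
\sN\xrightarrow{d}\sE\to L\xrightarrow{\kappa}\sN[1]
\]
with $\sE$ a vector bundle and $\sN$ a coherent sheaf. Let $\stZ_1$ be the extension with class $\kappa$.

Given test data as in the definition, let $\stT=\stZ_1\amalg_{\stT'}\stT''$. It suffices to retract $\stT$ onto $\stZ_1$. The stack $\stT$ is a square-zero extension of $\stZ_0$ by a sheaf $\sM$, with class $\tau$, say. There is a surjection $\pi\colon\sM\to\sN$ with $\pi\tau=\kappa$. Its kernel is pushed forward from $\stT_0$, so $\Ext^1(\sE,\ker\pi)=0$.

As $\kappa$ vanishes on $\sE$, it follows that $\tau$ does too. Hence $\tau=a\kappa$ for some $a\colon\sN\to\sM$. Then $(\pi a-1)\kappa=0$, so $\pi a-1=cd$ for some $c\colon\sE\to\sN$. Lift $c$ to $\tilde c\colon\sE\to\sM$ and replace $a$ by $a-\tilde cd$. Now $\pi a=1$ and $\tau=a\kappa$. So there is a morphism $\stT\to\stZ_1$ under $\stZ_0$ inducing $a$ on ideals, and it restricts to an automorphism of $\stZ_1$. Composing with the inverse gives a retraction.
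\end{proof}

\begin{lemma}\label{L:hull}
Let $\stZ_0\inj\stZ_1$ be a $1$-smooth extension of finite type, with $\stZ_0$ linearly fundamental. Then it extends to a formally versal adic sequence over $\stX$. If $\stX$ has affine stabilizers, then $\stZ_1$ is the first neighborhood of $\stZ_0$ in a smooth $\stX$-stack of finite presentation.
\end{lemma}

\begin{proof}
The second assertion follows from the first and Theorem~\ref{T:alg}. Call a closed immersion of nilpotent thickenings of $\stZ_0$ \emph{small} if its ideal is killed by the ideal of $\stZ_0$. We construct $\stZ_n$ so that
\begin{itemize}
\item[$(*_n)$] every small extension of $\stZ_{n-1}$ admits a morphism to $\stZ_n$ under $\stZ_{n-1}$.
\end{itemize}
By taking pushouts, $(*_n)$ implies that for any small $\stT'\inj\stT''$, a morphism $\stT'\to\stZ_{n-1}$ under $\stZ_0$ extends to $\stT''\to\stZ_n$. Together, these conditions therefore give formal versality. Condition $(*_1)$ holds by $1$-smoothness.

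Suppose that $\stZ_1,\dots,\stZ_n$ are constructed. The stack $\stZ_n$ is linearly fundamental, so every square-zero extension of it maps to the $1$-smooth extension given by Lemma~\ref{L:first}. Let $\stZ'$ be the largest small extension of $\stZ_n$ contained in the latter. Then every small extension of $\stZ_n$ maps to $\stZ'$. Let $\sJ$ and $\sM$ be the ideals of $\stZ_0$ and $\stZ_n$ in $\stZ'$, so that $\sJ^{n+1}\subseteq\sM$ and $\sJ\sM=0$. Let $\stZ'_k\inj\stZ'$ be defined by $\sJ^{k+1}$.

By $1$-smoothness, $\stZ'_1$ retracts onto $\stZ_1$. By $(*_2),\dots,(*_n)$, the retraction extends to $\stZ'_n\to\stZ_n$. Its restriction to $\stZ_n$ is the identity on $\stZ_1$, and hence is an automorphism. So $\stZ'_n$ retracts onto $\stZ_n$. This means that the class of $\stZ'$ vanishes in $\Ext^1(\LL_{\stZ_n/\stX},\sM/\sJ^{n+1})$. It therefore comes from an extension $\stZ_{n+1}$ of $\stZ_n$ by $\sJ^{n+1}$. The resulting morphism $\stZ'\to\stZ_{n+1}$ proves $(*_{n+1})$.

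Finally, let $\sI$ be the ideal of $\stZ_0$ in $\sO_{\stZ_{n+1}}\subseteq\sO_{\stZ'}$. Then $\sJ=\sI+\sM$, so $\sI^{n+1}=\sJ^{n+1}$ and $\sI^{n+2}=0$. Thus the sequence remains adic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:factor}\textup{(2)}]\quad

\smallskip\noindent\textbf{Step 1: Reductions.}
We may assume that $\stX$ is quasi-compact. A solution pulls back along an affine morphism of targets, so by (F5) we may assume that $\stX$ is of finite presentation over $\ZZ$. Write $\stZ=[\Spec A/G]$ and replace $\stX$ by $\stX\times BG$. The large finitely generated $G$-stable subrings of $A$ express $\stZ$ as a limit of stacks $\stZ^\lambda\in\Cat$ of finite type. It suffices to embed one of them in a smooth fundamental $\stX$-stack.

\smallskip\noindent\textbf{Step 2: Neighborhoods over two localizations of $\ZZ$.}
Fix $\lambda$ and a $1$-smooth extension $\stZ^\lambda\inj\stZ^\lambda_1$ of finite type. Lemma~\ref{L:hull} applies over $\QQ$. By spreading out, there is an $N\geq2$ such that, over $\Lambda_1=\ZZ[1/N]$, the stack $\stZ_1^\lambda$ is the first neighborhood of $\stZ^\lambda$ in a smooth $\stX$-stack $\stY$.

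Let $\Lambda_2$ be the ring obtained from $\ZZ$ by inverting all integers prime to $N$. By (F3), $\stZ^\mu\otimes\Lambda_2$ is linearly fundamental for some $\mu\geq\lambda$. Choose a vector bundle $\stP=[\Aff^m/G]$ over $BG$ and a closed immersion $\stZ^\mu\inj\stZ^\lambda\times_{BG}\stP$ over $\stZ^\lambda$. Let $\stZ_1^\mu$ be the first neighborhood of $\stZ^\mu$ in $\stZ_1^\lambda\times_{BG}\stP$.

The extension $\stZ_1^\mu$ is $1$-smooth. Indeed, the $\stZ_1^\lambda$-component of a test morphism extends by assumption. Its $\stP$-component is a section of a vector bundle, and extends because $H^1$ vanishes on $\stT_0$. The resulting morphism lands in $\stZ_1^\mu$ because the ideal of $\stT_0$ has square zero.

Over each $\Lambda_i$, the stack $\stZ_1^\mu$ is the first neighborhood of $\stZ^\mu$ in a smooth stack $\stY^{(i)}$ over $\stX\otimes\Lambda_i$. For $i=1$, take $\stY\times_{BG}\stP$. For $i=2$, use Lemma~\ref{L:hull}.

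\smallskip\noindent\textbf{Step 3: Gluing.}
Over $\QQ$, the neighborhoods of $\stZ^\mu$ in $\stY^{(1)}$ and in $\stY^{(2)}$ are two formally versal sequences that agree to first order. They are isomorphic by Lemma~\ref{L:rigid}(1). By fpqc descent of affine morphisms to $BG$, the two sequences glue to an adic sequence $\stZ^\mu_\bullet$ over $\ZZ$. The morphisms to $\stX$ glue as well. Indeed, $\stX$ is of finite presentation and $\Lambda_2$ is the union of the rings $\ZZ[1/N']$ with $N'$ prime to $N$, so for each term this is Zariski gluing.

\smallskip\noindent\textbf{Step 4: Algebraization.}
Proposition~\ref{P:weak} gives a fundamental pair $(\stW,\stZ^\mu)$ of finite type over $\stX$ with $\stW_1=\stZ_1^\mu$ and $\Gr\stW_\bullet\simeq\Gr\stZ_\bullet^\mu$. Smoothness of $\stW\to\stX$ along $\stZ^\mu$ can be checked after the flat and jointly surjective base changes $\Spec\Lambda_i\to BG$. There, $\stZ^\mu_\bullet$ becomes the sequence of neighborhoods of an affine scheme in a smooth stack, so it is formally versal. Lemma~\ref{L:rigid} gives smoothness along $\stZ^\mu$, and we conclude by shrinking.
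\end{proof}

\subsection{Fundamental sources}

For a general fundamental source, the obstruction groups above do not vanish. Instead, we embed $\stZ$ in a fundamental stack that is \'etale over a possibly singular cone $\VV(\sF)=\Spec\Sym\sF$, and then write down a smooth stack by one explicit equation. The next lemma will ensure that this stack contains $\stZ$.

\begin{lemma}\label{L:perfect}
Let $i\colon\stZ\inj\stQ$ be a closed immersion of fundamental stacks of finite type over a noetherian ring. Let $\sK\to\sG$ be a map from a perfect complex to a coherent sheaf on $\stQ$, and let $\sigma\in H^0(\stZ,Li^*\sK)$. Then there is a surjection $\sE\to\sG$ from a vector bundle such that the image of $\sigma$ in $\Gamma(\stZ,i^*\sG)$ lifts to $\Gamma(\stZ,i^*\sE)$.
\end{lemma}

\begin{proof}
Suppose that $\sK$ has Tor-amplitude $[-d,b]$ with $d\geq0$ and $b>0$. By Lemma~\ref{L:lift}(2), there is a map $V_\stQ[-b]\to\sK$ that is surjective on $\sH^b$. By Proposition~\ref{P:vanish}(3), we can assume that its composite with $\sK\to\sG$ is zero. Replacing $\sK$ by the cone lowers $b$. So we may assume that $b=0$.

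Surjectivity can always be achieved by adding a summand to $\sE$. It therefore suffices to prove the following claim: if $\sK$ has Tor-amplitude $[-d,0]$ and $j\geq0$, then every $\sigma\in H^j(\stZ,Li^*\sK)$ comes from $H^j(\stZ,i^*\sE)$ for some map $\sE\to\sK$ from a vector bundle.

We use induction on $d$, the case $d=0$ being trivial. Choose an exact triangle $\sK_1\to\sE_0\to\sK$, with $\sE_0$ a vector bundle surjecting onto $\sH^0(\sK)$. Then $\sK_1$ has Tor-amplitude $[1-d,0]$. By induction, the boundary of $\sigma$ comes from a class $\tau\in H^{j+1}(\stZ,i^*\sE_1)$, for some vector bundle $\sE_1\to\sK_1$. Choose a surjection $W\to\ZZ$ with $H^{j+1}(\stZ,i^*\sE_1\otimes W^\vee)=0$. Since $\sE_1\to\sE_1\otimes W^\vee$ is locally split,
\[
\sE=\coker\bigl(\sE_1\to\sE_0\oplus(\sE_1\otimes W^\vee)\bigr)
\]
is a vector bundle. The map $\sE_1\to\sK_1$ and the projection to $\sE_0$ extend to a morphism of triangles, with third component $\sE\to\sK$. The class $\tau$ vanishes in both summands of the middle term, so it is the boundary of some $\sigma'\in H^j(\stZ,i^*\sE)$. The image of $\sigma'$ has the same boundary as $\sigma$, so the difference comes from $\sE_0$. As $\sE_0\to\sK$ factors through $\sE$, the claim follows.
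\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:factor}\textup{(3)}]
Let $R$ be the noetherian base ring. By a limit argument, we may assume that $\stZ$ is of finite type over $R$. Choose a closed immersion $\stZ\inj\stP=[\Aff^m_R/G]$, and put $\stX'=\stX\times_R\stP$. This stack is smooth over $\stX$.

\smallskip\noindent\textbf{Step 1: A coherent sheaf that detects automorphisms.}
Let $p\colon U\to\stX$ be a smooth surjection from an affine scheme. It is quasi-affine, so $U\to\VV(p_*\sO_U)$ is a monomorphism. As $\sF$ runs through the coherent subsheaves of $p_*\sO_U$, the closed subschemes $U\times_{\VV(\sF)}U$ of the noetherian scheme $U\times_\stX U$ decrease to the diagonal. Hence $U\to\VV(\sF)$ is a monomorphism for some $\sF$. Put $\sG=\sF^\vee$. Since $p$ is flat, this monomorphism is given by a section of $p^*\sG$.

Let $x\in\stX(T)$ for a scheme $T$. We claim that an automorphism of $x$ is trivial if it fixes every functional $x^*\sF\to\sO_T$ that locally comes from $x^*\sG$. Indeed, $x$ lifts locally to $U$. The corresponding point of $\VV(\sF)$ is such a functional, and it has no nontrivial automorphisms.

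\smallskip\noindent\textbf{Step 2: Embedding $\stZ$ in a cone.}
Choose a perfect complex $\sK$ and a map $\sK\to\sG$ that is surjective on $\sH^0$. By Lemma~\ref{L:lift}(2), there is a map $\sigma\colon V_\stZ\to L\eta^*\sK$ that is surjective on $\sH^0$. The induced map $\bar\sigma\colon V_\stZ\to\eta^*\sG$ is then surjective.

On $\stX'$, put $\sG'=\sG\boxtimes V_\stP^\vee$ and $\stY=\VV(\sF\boxtimes V_\stP)$. For $T\to\stX'$, the pairing between $\sF$ and $\sG$ gives a natural map
\[
\iota\colon\Gamma(T,\sG'_T)\to\Hom_{\stX'}(T,\stY).
\]
The morphism $\iota(\bar\sigma)\colon\stZ\to\stY$ is a monomorphism. To see this, note that $\stZ\to\stP$ is a monomorphism. So it suffices to show that an automorphism of a point in the image is trivial if it is trivial in $\stP$. This follows from Step~1 and the surjectivity of $\bar\sigma$.

A monomorphism of finite type is unramified. By Theorem~\ref{T:factor}(1), $\iota(\bar\sigma)$ factors as a closed immersion $i\colon\stZ\inj\stQ$ followed by an \'etale morphism $\theta\colon\stQ\to\stY$, with $\stQ$ fundamental. Apply Lemma~\ref{L:perfect} to the pull-back of $\sK\boxtimes V_\stP^\vee\to\sG'$. We obtain a vector bundle $\sE$ on $\stQ$, a surjection $\phi\colon\sE\to\sG'_\stQ$, and a section $e_0\in\Gamma(\stZ,i^*\sE)$ with $\phi(e_0)=\bar\sigma$.

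\smallskip\noindent\textbf{Step 3: The smooth stack.}
A $T$-point of the total space of $\sE$ is a pair $(y,e)$ with $y\in\stQ(T)$ and $e\in\Gamma(T,y^*\sE)$. Let $\stW$ be the substack defined by the equality of $\stX'$-morphisms
\[
\theta(y)=\iota(\phi_y(e)).
\]
It is closed because $\stY\to\stX'$ is affine, so $\stW$ is fundamental. The pair $(i,e_0)$ is a closed immersion $\stZ\inj\stW$. It remains to check that $\stW\to\stX'$ is formally smooth.

Let $T\inj T'$ be a square-zero extension of affine schemes over $\stX'$, and let $(y,e)\in\stW(T)$ be a point over $\stX'$. Lift $\phi_y(e)$ to a section $g\in\Gamma(T',\sG'_{T'})$. Then $\iota(g)$ extends $\theta(y)$. Since $\theta$ is \'etale, $y$ extends to a point $y'\in\stQ(T')$ with $\theta(y')=\iota(g)$. Since $\phi_{y'}$ is surjective, so is
\[
\Gamma(T',y'^*\sE)\to\Gamma(T,y^*\sE)\times_{\Gamma(T,\sG'_T)}\Gamma(T',\sG'_{T'}).
\]
If $e'$ is a preimage of $(e,g)$, then $(y',e')\in\stW(T')$ extends $(y,e)$.
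\end{proof}

\section{Smooth and syntomic neighborhoods}

We now complete the proof of Theorem~\ref{T:local}. As in \cite[\S5.1]{AHHLR}, we cut out $\stW$ in a smooth $\stX$-stack. That stack is now supplied by Theorem~\ref{T:factor}, in place of the resolution property.

\begin{proof}[Proof of Theorem~\ref{T:local}\textup{(2)}]
By Theorem~\ref{T:factor}(2), there is a closed immersion of $\stW_0$ into a fundamental stack $\stY$ that is smooth over $\stX$. Put $\stY_0=\stY\times_\stX\stX_0$. Since $f_0$ is syntomic, $\stW_0\inj\stY_0$ is a transversally regular immersion over $\stX_0$. In particular, its ideal $\sJ$ is of finite type and $\sN=\sJ/\sJ^2$ is a vector bundle.

\smallskip\noindent\textbf{Step 1: We may assume that $\sN$ extends to $\stY$.}
A surjection $V_{\stW_0}\to\sN$ splits, so $\sN$ is the image of an idempotent $\epsilon$. Let $\stY'\to\stY$ be the smooth affine morphism parametrizing idempotent endomorphisms of $V_\stY$. Then $\epsilon$ defines a closed immersion $\stW_0\inj\stY'$. The conormal bundle of $\stW_0$ in $\stY'\times_\stX\stX_0$ is an extension of $\Omega_{\stY'/\stY}|_{\stW_0}$ by $\sN$, and this extension splits. Both summands extend to $\stY'$, with $\sN$ extending as the image of the universal idempotent. After replacing $\stY$ by $\stY'$, we have $\sN=\sE|_{\stW_0}$ for a vector bundle $\sE$ on $\stY$.

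\smallskip\noindent\textbf{Step 2: Lifting the equations.}
Write $\stY=[\Spec A/G]$, and let $I\subseteq A$ be the ideal of $\stW_0$. After inverting $1+I^G$, every closed point lies in $\stW_0$, by (F1). The localized stack is therefore linearly fundamental, by (F3). On it, the map
\[
\sE\to\sJ/\sJ^2\subseteq\sO_{\stY_0}/\sJ^2
\]
lifts to the structure sheaf. So after shrinking $\stY$, it lifts to a map $s\colon\sE\to\sO_\stY$. Let $\stW$ be the zero locus of $s$.

\smallskip\noindent\textbf{Step 3: Conclusion.}
By Nakayama's lemma, $s$ generates $\sJ$ near $\stW_0$. Thus $\stW\times_\stX\stX_0=\stW_0$ after shrinking. In smooth charts, the components of $s$ form a regular sequence on the fibers of $\stY\to\stX$ at the points of $\stW_0$. By \cite[11.3.8]{EGA}, $\stW\to\stX$ is syntomic near $\stW_0$. If $f_0$ is smooth, then $\stW\to\stX$ is also smooth there. A final shrinking gives $f$.
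\end{proof}

\appendix
\section{Non-existence of smooth extensions}

The classical non-liftability of $\alpha_p$ shows that parts (1) and (2) of Theorem~\ref{T:local} cannot be merged.

\begin{example}\label{E:alpha}
Let $\stX=\Spec\ZZ$, $\stX_0=\Spec\FF_p$ and $\stW_0=B\alpha_p$. Then $\stW_0$ is fundamental and smooth over $\stX_0$. Suppose that it has a flat extension $\stW_1$ over $\ZZ/p^2$. This extension is smooth, so the canonical point of $B\alpha_p$ lifts to a section of $\stW_1$. The section is finite and flat of degree $p$, because its reduction is. Its automorphism group is thus a finite flat lift of $\alpha_p$ to $\ZZ/p^2$. By \cite{TO}, such a lift is given by elements $a,b\in p\ZZ/p^2\ZZ$ such that $ab$ is $p$ times a unit. This is impossible.
\end{example}

\begin{thebibliography}{AHHLR}

\bibitem[Alp]{Alp} J.~Alper, \emph{Adequate moduli spaces and geometrically reductive group schemes}, Algebr. Geom. \textbf{1} (2014).

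\bibitem[AHHLR]{AHHLR} J.~Alper, J.~Hall, D.~Halpern-Leistner and D.~Rydh, \emph{Artin algebraization for pairs with applications to the local structure of stacks and Ferrand pushouts}, Forum Math. Sigma \textbf{12} (2024). Numbering as in arXiv:2205.08623v1.

\bibitem[AHL23]{AHL23} J.~Alper, J.~Hall and D.~B.~Lim, \emph{Coherently complete algebraic stacks in positive characteristic}, arXiv:2309.01388.

\bibitem[AHR]{AHR} J.~Alper, J.~Hall and D.~Rydh, \emph{The \'etale local structure of algebraic stacks}, arXiv:1912.06162. Numbering as in the version cited in \cite{AHHLR}.

\bibitem[AH26]{AH26} J.~Alper and D.~Halpern-Leistner, \emph{The intrinsic approach to moduli theory}, arXiv:2603.21412.

\bibitem[BK]{BK} A.~Bertoloni Meli and T.~Koshikawa, \emph{Cuspidal sheaves on the stack of L-parameters}, arXiv:2611.00220.

\bibitem[CPSK]{CPSK} E.~Cline, B.~Parshall, L.~Scott and W.~van der Kallen, \emph{Rational and generic cohomology}, Invent. Math. \textbf{39} (1977).

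\bibitem[DH]{DH} N.~Deshmukh and J.~Hall, \emph{On the motivic homotopy type of algebraic stacks}, arXiv:2304.10631.

\bibitem[EGA]{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie}, Publ. Math. IH\'ES \textbf{28} (1966).

\bibitem[FvdK]{FvdK} V.~Franjou and W.~van der Kallen, \emph{Power reductivity over an arbitrary base}, Doc. Math., Extra Vol. Suslin (2010).

\bibitem[Hal]{Hall} J.~Hall, \emph{Openness of versality via coherent functors}, J. Reine Angew. Math. \textbf{722} (2017).

\bibitem[HR15]{HR15} J.~Hall and D.~Rydh, \emph{Algebraic groups and compact generation of their derived categories of representations}, Indiana Univ. Math. J. \textbf{64} (2015).

\bibitem[HR19]{HR19} J.~Hall and D.~Rydh, \emph{Coherent Tannaka duality and algebraicity of Hom-stacks}, Algebra Number Theory \textbf{13} (2019).

\bibitem[Jan]{Jan} J.~C.~Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.

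\bibitem[Ols]{Ols} M.~Olsson, \emph{Deformation theory of representable morphisms of algebraic stacks}, Math. Z. \textbf{253} (2006).

\bibitem[Ryd11]{Ryd11} D.~Rydh, \emph{The canonical embedding of an unramified morphism in an \'etale morphism}, Math. Z. \textbf{268} (2011).

\bibitem[Ryd15]{Ryd15} D.~Rydh, \emph{Noetherian approximation of algebraic spaces and stacks}, J. Algebra \textbf{422} (2015).

\bibitem[Ryd23]{Ryd23} D.~Rydh, \emph{Absolute noetherian approximation of algebraic stacks}, arXiv:2311.09208.

\bibitem[Sch]{Sch} M.~Schlessinger, \emph{Functors of Artin rings}, Trans. Amer. Math. Soc. \textbf{130} (1968).

\bibitem[TO]{TO} J.~Tate and F.~Oort, \emph{Group schemes of prime order}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{3} (1970).

\bibitem[vdK]{vdK} W.~van der Kallen, \emph{Good Grosshans filtration in a family}, Autour des sch\'emas en groupes III, Panor. Synth\`eses \textbf{47} (2015); arXiv:1109.5822.

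\end{thebibliography}

\end{document}
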